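\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\Gr{\operatorname{Gr}}\def\alt{\operatorname{alt}}\def\Jac{\operatorname{Jac}}
\def\F{\mathcal F}\def\E{\mathcal E}\def\G{\mathcal G}\def\O{\mathcal O}\def\L{\mathcal L}
\def\K{\mathcal K}\def\Conv{\mathcal C}\def\eps{\varepsilon}
\def\<{\langle}\def\>{\rangle}
\def\ev{\mathrm{ev}}

\begin{document}
\title{Quasi-periodicity of the pentagram map in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
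\subjclass[2020]{Primary: 37J70. Secondary: 14M15, 14H70, 15B48.}
\keywords{Pentagram map, twist map, total positivity, spectral curve, cyclic polytopes.}

\begin{abstract}
The pentagram map, introduced by Schwartz in 1992, is known to move almost every convex polygon in the plane quasi-periodically, up to projective transformations. We show that this holds for every convex polygon, and in every dimension. For $n\ge 2d+2$, the short-diagonal map of Khesin and Soloviev preserves convex $n$-gons in $\R\P^d$, and their moduli space is a disjoint union of tori on which a fixed power of the map acts by translations. The starting point is the stacked twist construction of Galashin and Lam, applied to a polygon and its alternation. We also show that the iterates of a convex polygon collapse to a point ($d$ even) or to a line ($d$ odd), and we compute the limit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
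\tableofcontents

\section{Introduction}

\subsection{The pentagram map and its orbits}
The pentagram map $T$ replaces a convex polygon with the smaller polygon cut out by its shortest diagonals. It commutes with projective transformations, and so acts on the moduli space of convex $n$-gons. Schwartz \cite{Sch92} introduced it and conjectured that this action is quasi-periodic. Ovsienko, Schwartz, and Tabachnikov \cite{OST} and Soloviev \cite{Sol} proved that $T$ is completely integrable on closed polygons, with the consequence that \emph{almost every} convex polygon has a quasi-periodic orbit. This leaves open what happens on the singular level sets of the integrals. In many integrable systems such level sets contain separatrices, whose points are not even recurrent.

Khesin and Soloviev \cite{KS} extended $T$ to polygons in $\R\P^d$. Their \emph{short-diagonal map} has a Lax representation, but to our knowledge it was not known for any $d\ge3$ whether it preserves convexity, or whether the orbits of convex polygons are bounded.

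Our first main result answers these questions for all $d\geq 2$ and $n\ge 2d+2$. The map $T$ preserves convexity, and \emph{every} convex $n$-gon in $\R\P^d$ lies on a torus in the moduli space on which $T^{2n}$ is a translation. The absence of exceptional orbits is new already for $d=2$.

\subsection{Stacking a polygon on its alternation}
To prove parity duality for the amplituhedron, Galashin and Lam \cite{GL} stack a totally positive matrix on top of a matrix whose alternation is totally positive, and apply the twist map of \cite{MS}. The circular minors of such a stack never vanish. Positivity of the output can therefore be checked at a single cyclically symmetric point.

A convex polygon in $\R\P^d$ is a totally positive $(d+1)\times n$ matrix $V$, up to column rescaling. We stack $V$ on its own alternation. The columns of the twist are then exactly the short-diagonal hyperplanes of the polygon, and the argument of \cite{GL} shows that $T$ preserves convexity. The same argument shows that one of the integrals of $T$ is a proper function.

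It follows that convexity cannot be lost under any real isospectral deformation. We use this to show that the spectral data of a convex polygon is always a line bundle on the \emph{normalization} of the spectral curve, however singular that curve may be. The Jacobian of the normalization is compact, and it supplies the tori.

\subsection{The limit flag}
In the plane, the polygons $T^m(P)$ shrink exponentially to a point \cite{Sch92}, and Glick \cite{Gli} showed that this point is an eigenvector of a conserved linear operator. Our second main result extends this to $\R\P^d$. We define a conserved operator $G$ on $\R^{d+1}$ and show that, for each $r\equiv d+1\pmod 2$, the span of any $r$ vertices of $T^m(P)$ converges to the dominant $r$-dimensional invariant subspace of $G$.

\subsection*{Outline}
Section~\ref{sec:tp} collects background on total positivity. We state the main results in Section~\ref{sec:main}. In Section~\ref{sec:stack} we introduce the stacking operator and deduce that $T$ preserves convexity. In Section~\ref{sec:sheaf} we state the properties of the spectral sheaf and deduce quasi-periodicity from them. Section~\ref{sec:ex} contains examples. The postponed proofs occupy Sections~\ref{sec:stackproofs}, \ref{sec:limitproofs}, and~\ref{sec:sheafproofs}, and Section~\ref{sec:open} lists some open problems.

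\section{The totally positive Grassmannian}\label{sec:tp}

Let $1\le r<n$, and let $U$ be a real $r\times n$ matrix of rank $r$. We extend its columns to all $j\in\Z$ by $u_{j+n}=(-1)^{r-1}u_j$, so that each row becomes a sequence. We write $\Delta_I(U)$ for the maximal minor with column set $I$, and call this minor \emph{circular} if $I$ is an interval. The matrix $U$ is \emph{positive} (\emph{nonnegative}) if $\Delta_I(U)>0$ (resp., $\ge0$) for all $I\subset\{1,\dots,n\}$. Any $n$ consecutive columns then form a positive (nonnegative) matrix. The row spans of such matrices form $\Gr_{>0}(r,n)$ and $\Gr_{\ge0}(r,n)$. For a sequence $\psi$, let $\alt(\psi)_j:=(-1)^j\psi_j$.

We use the following standard facts. See \cite{Pos} for (a), \cite{Kar19} for (b), and \cite{GK,Kar17} for (c) and (d).

\begin{proposition}\label{prop:facts}\leavevmode
\begin{enumerate}[\normalfont(a)]
\item $\Gr_{>0}(r,n)$ is connected and dense in $\Gr_{\ge0}(r,n)$. A point of $\Gr_{\ge0}(r,n)$ with nonzero circular minors lies in $\Gr_{>0}(r,n)$.
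\item The sequences $j\mapsto e^{2\pi i cj/n}$, for $c=-\frac{r-1}2,-\frac{r-3}2,\dots,\frac{r-1}2$, span a point of $\Gr_{>0}(r,n)$, called the \emph{cyclically symmetric point}.
\item A vector in a point of $\Gr_{\ge0}(r,n)$ changes sign at most $r-1$ times, ignoring zeros. For a nonzero vector in a point of $\Gr_{>0}(r,n)$, this holds however signs are assigned to its zeros.
\item If $U\in\Gr_{>0}(r,n)$, then $\alt(U^\perp)\in\Gr_{>0}(n-r,n)$.
\end{enumerate}
\end{proposition}

By (a), the set $\Gr_{>0}(r,n)$ is open and closed in the locus where the circular minors are nonzero. This gives the continuity principle used in \cite{GL}.

\begin{lemma}\label{lem:cont}
Suppose that all members of a connected continuous family of $r$-planes have nonzero circular minors. If one member lies in $\Gr_{>0}(r,n)$, then all of them do.
\end{lemma}

\section{Convex polygons and the pentagram map}\label{sec:main}

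Throughout the paper we fix $d\ge2$, set $k:=d+1$ and $\eps:=(-1)^{k-1}$, and assume that $n\ge 2k$. A sequence $\psi$ is \emph{$\eps$-periodic} if $\psi_{j+n}=\eps\psi_j$.

\begin{definition}
A labeled $n$-gon $P$ in $\R\P^d$ is \emph{convex} if its vertices lift to the columns $v_1,\dots,v_n$ of a matrix $V$ whose row span lies in $\Gr_{>0}(k,n)$. The moduli space of convex $n$-gons up to projective transformations is $\Conv:=\Gr_{>0}(k,n)/\R_{>0}^n$.
\end{definition}

For $d=2$ this is ordinary convexity. After a linear change of coordinates, we may assume that $V$ is positive. Put $a_s(j):=\Delta_{[j,j+k]\setminus\{j+s\}}(V)$ for $0\le s\le k$. These numbers are positive and $n$-periodic in $j$. Define difference operators by
\[
(L_+\psi)_j:=\sum_{s\text{ even}}a_s(j)\psi_{j+s},\qquad (L_-\psi)_j:=\sum_{s\text{ odd}}a_s(j)\psi_{j+s},\qquad L:=L_+-L_-.
\]
By Cramer's rule, $Lv=0$. Thus the kernel of $L$ is the row span of $V$.

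\begin{definition}
The \emph{pentagram map} sends $P$ to the polygon $T(P)$ with vertices $v':=L_+v=L_-v$. We write $V'$ for the matrix with columns $v'_j$.
\end{definition}

So $v'_j$ is the Radon point of $v_j,\dots,v_{j+k}$. Up to relabeling, $T$ is the map of \cite{KS}, which intersects $d$ consecutive short-diagonal hyperplanes $H_i:=\operatorname{span}(v_i,v_{i+2},\dots,v_{i+2d-2})$. Indeed, each of $H_{j+2-d},\dots,H_{j+1}$ contains either all terms of $(L_+v)_j$ or all terms of $(L_-v)_j$.

\begin{theorem}\label{thm:convex}
If $P$ is convex, then so is $T(P)$.
\end{theorem}

The following is our first main result.

\begin{theorem}\label{thm:main}
The space $\Conv$ is a disjoint union of embedded compact tori (of varying dimensions, possibly zero), on each of which $T^{2n}$ acts by a translation. In particular, $T$ is a homeomorphism of $\Conv$, and every orbit is quasi-periodic.
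\end{theorem}

To describe the iterates in $\R\P^d$ itself, define covectors $\xi_j$ by
\begin{equation}\label{eq:xi}
\<\xi_j,v_j\>=1/a_0(j),\qquad \<\xi_j,v_{j+1}\>=\dots=\<\xi_j,v_{j+k-1}\>=0.
\end{equation}
Up to rescaling, they are the columns of the twist of $V$ \cite{MS}. Define an operator on $\R^k$ by
\[
G(x):=\sum_{j=1}^n\<\xi_j,x\>\,v'_j.
\]
It does not depend on the choice of the lifts $v_j$. Let $\mu_1,\dots,\mu_k$ be its eigenvalues, in order of weakly decreasing modulus.

\begin{theorem}\label{thm:limit}
The operator $G$ is invertible, and it is the same for $P$ and $T(P)$. Let $1\le r<k$ with $r\equiv k\pmod2$. Then $|\mu_r|>|\mu_{r+1}|$, and as $m\to\infty$, the span of any $r$ distinct vertices of $T^m(P)$ converges exponentially fast to the sum $\Lambda_r$ of the generalized eigenspaces of $\mu_1,\dots,\mu_r$.
\end{theorem}Thus $P$ collapses to the point $\Lambda_1$ if $d$ is even, and to the line $\Lambda_2$ if $d$ is odd.

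\subsection{Motivation and further remarks}
We compare these statements with earlier work.

\begin{remark}
For $d=2$, Theorem~\ref{thm:convex} is elementary. Schwartz proved that orbits in $\Conv$ are relatively compact \cite{Sch92} and that almost all of them are recurrent \cite{Sch01}. Theorem~\ref{thm: main-placeholder}\end{remark}

\end{document}
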